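\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bs}{\backslash}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Spec}{\operatorname{Spec}}
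\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Special divisors with affine complement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the Baily--Borel compactification of an orthogonal modular variety of dimension at least $7$, all but finitely many irreducible special divisors have affine complement, although in general they are not $\Q$-Cartier. We prove this uniformly in almost all characteristics and show that it fails in dimensions $4$, $5$ and $6$. We give applications to algebras of meromorphic modular forms and to moduli spaces of K3 surfaces.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Consider an even lattice $L$ of signature $(n,2)$ with quadratic form $Q(x)=\frac12(x,x)$, and put $V=L\otimes\Q$. Let $\calD^+$ be one of the two components of
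\[
\{[z]\in\mathbb{P}(V_\C):\ (z,z)=0,\ (z,\bar z)<0\},
\]
and let $\Gamma$ be a congruence subgroup of $\Orth(L)$ stabilizing it. The Baily--Borel compactification $X_\Gamma^*$ of $X_\Gamma=\Gamma\bs\calD^+$ is a normal projective variety. Its boundary consists of points and curves, indexed by the $\Gamma$-orbits of isotropic lines and planes in $V$. For $\lambda\in V$ with $Q(\lambda)>0$, we denote by $Z_\lambda\subset X_\Gamma^*$ the closure of the image of $\calD_\lambda=\calD^+\cap\lambda^\perp$. We call the $Z_\lambda$ the \emph{prime special divisors}. We are concerned with the question of which of them have an affine complement.

The usual tool for such questions is a modular form with known divisor. If a meromorphic modular form of non-zero weight has all its zeros and poles on a divisor $H$, then $X_\Gamma\setminus H$ is quasi-affine. Borcherds applied this to Enriques surfaces \cite{Bo1}, and Borcherds, Katzarkov, Pantev and Shepherd-Barron applied it to K3 surfaces \cite{BKPS}. By a theorem of Bruinier \cite[Theorem 1.1]{Br}, one can assemble $H$ from the members of any infinite family of Heegner divisors which satisfies a $p$-adic boundedness condition. See also \cite{BBK} and \cite{Ma}.

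For a single prime divisor there is usually no such modular form. The divisor need not even be $\Q$-Cartier along the boundary \cite{BF}. For instance, the compactified moduli space of K3 surfaces of degree $2d$ has Picard rank one \cite{HLMY}, whereas the rank of its divisor class group grows with $d$. Looijenga used the obstruction at the boundary to show that the complement of the discriminant in this moduli space is in general not affine \cite[Section 3]{Lo}. In the positive direction, Bruinier and M\"oller proved, for lattices splitting a hyperbolic plane, that the rays spanned by primitive Heegner divisors converge to the ray of the Hodge class \cite{BM}. Because the divisors are not $\Q$-Cartier, this does not decide the question. We answer it up to finitely many exceptions.

\begin{theorem}
\label{thm:main}
If $n\geq 7$, then $X_\Gamma^*\setminus Z$ is affine for all but finitely many prime special divisors $Z$.
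\end{theorem}

\begin{remark}
No condition is imposed on the lattice, the level, or the prime factors of $Q(\lambda)$. The bound on $n$ is sharp, since there are counterexamples for $n=4,5,6$ (Proposition \ref{prop:sharp}). Our proof does not give an explicit bound for the exceptions.
\end{remark}

\begin{corollary}
\label{cor:main}
Let $n\geq 7$. All but finitely many prime special divisors $Z$ have the following properties.
\begin{itemize}
\item[(i)] The algebra of meromorphic modular forms for $\Gamma$ of integral weight with poles only along $Z$ is finitely generated.
\item[(ii)] The variety $X_\Gamma\setminus Z$ is quasi-affine. It is affine if and only if $Z$ contains the boundary of $X_\Gamma^*$.
\item[(iii)] If $Z$ contains the boundary and $\Gamma$ is neat, then for every local system $\mathbb{E}$ of abelian groups the map $H^i_c(X_\Gamma,\mathbb{E})\to H^i_c(Z\cap X_\Gamma,\mathbb{E})$ is bijective for $i<n-1$ and injective for $i=n-1$.
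\end{itemize}
\end{corollary}

Looijenga proved finite generation for arrangements which are so sparse that the Koecher principle persists, in which case the generators have positive weight \cite{Lo}. Part (i) concerns the opposite situation, where there are also generators of negative weight.

Let $\mathcal{F}_{2d}$ be the moduli space of complex K3 surfaces with a primitive quasi-polarization of degree $2d$. Its prime special divisors are the irreducible Noether--Lefschetz divisors. The above results apply for every $d$, and for squarefree $d$ the condition in (ii) is automatic.

\begin{theorem}
\label{thm:k3}
If $d$ is squarefree, then all but finitely many irreducible Noether--Lefschetz divisors have affine complement in $\mathcal{F}_{2d}$.
\end{theorem}

An affine variety over a number field stays affine modulo almost all primes. Our last result says that the excluded primes can be chosen independently of the divisor.

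\begin{theorem}
\label{thm:int}
Let $n\geq 7$. There are a number field $F\subset\C$, an integer $M\geq 1$, and a projective model $\mathcal{X}$ of $X_\Gamma^*$ over $\calO_F[1/M]$ with the following property. All prime special divisors are defined over $F$, and for all but finitely many of them the complement of the Zariski closure in $\mathcal{X}$ is an affine scheme.
\end{theorem}

The proofs compare two quantities attached to a primitive vector $\lambda\in L$ of norm $m$. Modulo the Hodge class, the class of $Z_\lambda$ is given by coefficients of cusp forms, and so it has size $O(m^{n/4+1/2})$. This limits how far $Z_\lambda$ is from being $\Q$-Cartier. On the other hand, a modular form which vanishes on $Z_\lambda$ must vanish to order $\gg m^{n/2-1}$ along every boundary curve contained in $Z_\lambda$. We show that the complement is affine once the second quantity dominates the first.

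The technique of playing off Eisenstein coefficients against cusp form coefficients is taken from \cite{BBK}, \cite{Ma}, \cite{Br}, and the passage to primitive vectors follows \cite{BM}. Our estimate at the boundary is related to the computations in \cite{BF} and \cite{BZ}.

\section{Preliminaries}

We assume that $n\geq 7$ except in Section \ref{sect:sharp}. A prime special divisor $Z$ equals $Z_\lambda$ for a primitive $\lambda\in L$, unique up to sign and the action of $\Gamma$. We call $Q(\lambda)$ the \emph{norm} of $Z$. There are finitely many $Z$ of any given norm.

\subsection{Special divisors}
\label{sect:special}

For Theorem \ref{thm:main} we may replace $\Gamma$ by any subgroup $\Gamma'$ of finite index. In fact, $X_{\Gamma'}^*\to X_\Gamma^*$ is a finite surjective morphism of normal varieties. The preimage of $Z$ is therefore of pure codimension one, and is a finite union of prime special divisors of the same norm. A finite intersection of affine open subsets of $X_{\Gamma'}^*$ is affine, and by Chevalley's theorem affineness descends along finite surjective morphisms.

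Put $G=\Spin(V)$. We choose a compact open subgroup $U=\prod_p U_p\subset G(\A_f)$ which preserves $L$ and acts trivially on $L/N_0L$ for a sufficiently divisible $N_0\geq 3$. Until the end of Section \ref{sect:mainproof}, we take for $\Gamma$ the image of $G(\Q)\cap U$ in $\Orth(L)$. This group is neat, so $X=X_\Gamma$ is smooth and $\calD^+\to X$ is unramified.

\begin{lemma}
\label{lem:orbit}
There is an integer $N\geq1$ such that any two primitive vectors $\lambda,\lambda'\in L$ with $Q(\lambda)=Q(\lambda')>0$ and $\lambda\equiv\lambda'\pmod{NL}$ are $\Gamma$-equivalent.
\end{lemma}

\begin{proof}
For almost all $p$, the lattice $L_p$ is unimodular and splits two hyperbolic planes, and $U_p=\Spin(L_p)$. By Eichler's criterion, $U_p$ is then transitive on the primitive vectors of any given norm.

For each of the remaining primes, consider the map $(k,x)\mapsto(x,kx)$ from $U_p\times(V_p\setminus\{0\})$ to the $p$-adic manifold of pairs of non-zero vectors of equal norm. It is a submersion, because $\mathfrak{so}(V_p)x=x^\perp$ for $x\neq0$. Its image is thus an open neighborhood of the diagonal. The primitive vectors of $L_p$ form a compact set, so the image contains all pairs of primitive vectors of equal norm which are congruent modulo some fixed power of $p$. Let $N$ be the product of these prime powers.

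Given $\lambda,\lambda'$ as in the statement, we obtain $k\in U$ with $k\lambda=\lambda'$. Since $\lambda^\perp$ is isotropic, its spinor norm is surjective, and Witt's theorem gives $g\in G(\Q)$ with $g\lambda=\lambda'$. By strong approximation for the stabilizer $G_\lambda=\Spin(\lambda^\perp)$, we can write $g^{-1}k=g'k'$ with $g'\in G_\lambda(\Q)$ and $k'\in U\cap G_\lambda(\A_f)$. Then $gg'\in G(\Q)\cap U$ takes $\lambda$ to $\lambda'$.
\end{proof}

Let $\calL$ be the line bundle of modular forms of weight one on $X$. For a divisor $D$ we write $[D]$ for its class in $\Pic(X)_\Q/\Q\calL$.

\begin{proposition}
\label{prop:class}
The classes of the prime special divisors span a finite dimensional space. For any norm on this space, a prime special divisor $Z$ of norm $m$ satisfies $\|[Z]\|=O(m^{n/4+1/2})$.
\end{proposition}

\begin{proof}
For a subset $S=-S$ of $L/NL$ which is stable under $\Gamma$, put
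\[
H(m,S)=\frac12\sum_{\substack{x\in L,\ Q(x)=m\\ x+NL\in S}}\calD_x .
\]
This divisor descends to $X$. We apply the modularity theorem of Borcherds \cite{Bo2}, complemented by \cite{McG}, to the lattice $NL$. It states that the generating series of the classes of the Heegner divisors in the rational Picard group is a vector valued modular form of weight $\kappa=1+n/2$ for the Weil representation, whose constant term is a multiple of $\calL$. Modulo $\Q\calL$ it is a cusp form.

On a fixed finite cover of $X$, the divisor $2H(m,S)$ is the sum of those components of the $m$-th coefficient which are indexed by $S$. Pull-back to this cover is injective on $\Pic(X)_\Q/\Q\calL$. Hence the classes $[H(m,S)]$ span a finite dimensional space, and Hecke's bound gives $\|[H(m,S)]\|=O(m^{\kappa/2})$.

Now let $\lambda\in L$ be primitive of norm $m$, and let $S$ be the image of $\pm\Gamma\lambda$ in $L/NL$. By Lemma \ref{lem:orbit}, the set $\pm\Gamma\lambda$ consists of all primitive vectors of norm $m$ with class in $S$. No vector with class in $S$ is divisible by a prime factor of $N$. Moebius inversion therefore yields
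\begin{equation}
\label{eq:moebius}
Z_\lambda=\sum_{\substack{r^2\mid m\\ (r,N)=1}}\mu(r)\,H(m/r^2,r^{-1}S)
\end{equation}
on $X$. Since $\sum_r r^{-\kappa}$ converges, the assertion follows.
\end{proof}

For an isotropic plane $J\subset V$, let $C_J\subset X^*$ be the closure of the corresponding boundary curve.

\begin{lemma}
\label{lem:boundary}
The intersection of $Z_\lambda$ with the boundary is non-empty, and it is the union of the curves $C_J$ with $J\subset\lambda^\perp$.
\end{lemma}

\begin{proof}
The inclusion $\calD_\lambda\subset\calD^+$ induces a morphism of Baily--Borel compactifications with image $Z_\lambda$. So the intersection consists of the boundary components attached to the isotropic lines and planes in $\lambda^\perp$. By Meyer's theorem, $\lambda^\perp$ contains an isotropic line. For any such line $I$, the space $(I^\perp\cap\lambda^\perp)/I$ is indefinite of dimension $n-1\geq5$, and hence isotropic. Thus $I$ lies in an isotropic plane of $\lambda^\perp$.
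\end{proof}

\subsection{Representation numbers}

We need the following version of Tartakowsky's theorem for cosets. Related lower bounds for coefficients of Eisenstein series are proved in \cite{Br} and \cite{BM}. We include the argument, because it matters here that $m$ may be divisible by high powers of any prime.

\begin{lemma}
\label{lem:rep}
Let $K$ be a lattice in a positive definite rational quadratic space $(W,Q)$ of dimension $l\geq5$, and let $\nu\in W$. There are $c,m_0>0$ such that
\[
|\{y\in\nu+K:\ Q(y)=m\}|\geq c\,m^{l/2-1}
\]
for every rational $m\geq m_0$ which is represented by $\nu+K_p$ for all primes $p$.
\end{lemma}

\begin{proof}
After scaling, $Q$ is integral on $K+\Z\nu$. The theta series of $\nu+K$ is the sum of an Eisenstein series and a cusp form. By Siegel's formula for cosets (see \cite{Sh}) and Hecke's bound, the number in question is
\[
c_\infty m^{l/2-1}\prod_p\delta_p(m)+O(m^{l/4}),
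\]
where $c_\infty>0$ and
\[
\delta_p(m)=\lim_{j\to\infty}p^{j(1-l)}\,|\{x\in K/p^jK:\ Q(\nu+x)\equiv m \ (\mathrm{mod}\ p^j)\}|.
\]
As $l/2-1>l/4$, it suffices to bound the product from below.

Suppose that $p$ is odd, $K_p$ is unimodular, and $\nu\in K_p$. Then $Q(x)\equiv m\pmod p$ has at least $p^{l-1}-p^{l/2}-1$ non-zero solutions, and all of them are non-singular. Hence $\delta_p(m)\geq1-p^{1-l/2}-p^{1-l}$. The product of these bounds is positive.

Let $p$ be one of the finitely many other primes. Since $l\geq5$, there are isotropic vectors $x_1,x_2\in K_p$ with $\beta=(x_1,x_2)\neq0$. Fix $a>\ord_p(\beta)$. We claim that $m$ is represented by the compact open set $\Sigma=(\nu+K_p)\setminus p^aK_p$. If the given representation is not in $\Sigma$, then $\nu\in K_p$ and $p^{2a}\mid m$. In this case $x_1+(m/\beta)x_2\in K_p$ has norm $m$, and it lies in $\Sigma$ because its inner product with $x_2$ is $\beta$. This proves the claim. The gradient of $Q$ is bounded away from zero on $\Sigma$, so Hensel's lemma gives a positive lower bound for $\delta_p(m)$ which is independent of $m$.
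\end{proof}

\subsection{Symbolic powers and a criterion for affineness}

For a prime ideal $\fp$ of a domain $R$, let $\fp^{(t)}=R\cap\fp^tR_\fp$. We use two known results.

\begin{theorem}
\label{thm:ca}
Let $R$ be an excellent normal domain, and let $\fp\neq0$ be a prime ideal.
\begin{itemize}
\item[(i)] If $v$ is a divisorial valuation with center $\fp$, there is an $h_0>0$ such that for all $t\geq1$ every $x\in R$ with $v(x)\geq h_0t$ lies in $\fp^{(t)}$.
\item[(ii)] There is an integer $h\geq1$ such that $\fp^{(ht)}\subset\fp^t$ for all $t\geq1$.
\end{itemize}
\end{theorem}

\begin{proof}
All local rings of $R$ are analytically irreducible. Part (i) is the theorem of Izumi and Rees for $R_\fp$, see \cite{Re}, \cite{HS}. Analytic irreducibility also implies that the $\fp$-adic and the $\fp$-symbolic topologies agree \cite{Sch}. By Swanson's theorem \cite{Sw} they are then linearly equivalent, which is (ii).
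\end{proof}

If $\fd$ is a non-zero ideal, $\fd^{-1}$ denotes the fractional ideal $\{x:\ x\fd\subset R\}$, and $\fd^{-j}=(\fd^{-1})^j$ for $j>0$.

\begin{lemma}
\label{lem:crit}
Let $R$ be a normal noetherian domain, and let $\fz,\fd_1,\dots,\fd_s$ be distinct primes of height one. Let $\fb=\fp_1\cdots\fp_\ell$ be a product of $\ell\geq1$ non-zero ideals. Suppose that there are positive integers $a,e,t$ and integers $c_1,\dots,c_s$ such that
\begin{itemize}
\item[(i)] $\fb^a\subset\fd_i\fd_i^{-1}$ for all $i$,
\item[(ii)] $e\fz+\sum_i c_i\fd_i$ is the divisor of an element $\Psi$ of the fraction field,
\item[(iii)] $\fz^{(e)}\subset\fp_j^t$ for all $j$, and $t>a\ell\sum_i|c_i|$.
\end{itemize}
Then $Y=\Spec R\setminus V(\fz)$ is affine.
\end{lemma}

\begin{proof}
As $R$ is normal, $T=H^0(Y,\calO_Y)$ is the ring of fractions with poles only along $\fz$. Put $c=\sum_i|c_i|$, $\fa=\prod_i\fd_i^{-c_i}$ and $\fa'=\prod_i\fd_i^{c_i}$. By (ii) we have $\Psi\fa\subset\fz^{(e)}$ and $\Psi^{-1}\fa'\subset T$. Together with (i) this gives
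\begin{equation}
\label{eq:incl}
\fb^{ac}\subset\fa\fa'=(\Psi\fa)(\Psi^{-1}\fa')\subset\fz^{(e)}T.
\end{equation}
Taking $\ell$-th powers and using (iii), we find
\[
\fb^{ac\ell}T\subset(\fz^{(e)})^\ell T\subset\fb^tT\subset\fb\cdot\fb^{ac\ell}T.
\]
The ideal $\fb^{ac\ell}T$ is finitely generated, so by Nakayama's lemma it is annihilated by an element of $1+\fb T$. Since it is a non-zero ideal of a domain, this element is $0$. Hence $\fb T=T$, and \eqref{eq:incl} shows that $\fz T=T$.

Thus finitely many elements $f\in\fz$ generate the unit ideal of $T$. The open sets $Y_f=\Spec R[1/f]$ are affine, and therefore $Y$ is affine \cite[Exercise II.2.17]{Ha}.
\end{proof}

\section{Proofs}

\subsection{Fourier--Jacobi expansions}
\label{sect:fj}

Fix an isotropic plane $J\subset V$ and a basis $e_1,e_2$ of $J\cap L$. Choose $f_1,f_2\in V$ with $(e_i,f_j)=\delta_{ij}$ and $(f_i,f_j)=0$. The orthogonal complement $W$ of these four vectors is positive definite of dimension $n-2$. After changing the signs of $e_1,f_1$ if necessary, $\calD^+$ is parametrized by
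\[
z=\tau f_1+f_2+w-\sigma e_1+(\sigma\tau-Q(w))e_2,
\]
where $w\in W_\C$, $\Im(\tau)>0$, and
\[
\Delta(z):=\Im(\tau)\Im(\sigma)-Q(\Im(w))=-\tfrac14(z,\bar z)>0 .
\]
The group $\Gamma$ contains the Eichler transformations
\begin{align*}
(\tau,w,\sigma)&\mapsto(\tau,\,w,\,\sigma+b),\\
(\tau,w,\sigma)&\mapsto(\tau,\,w+u,\,\sigma),\\
(\tau,w,\sigma)&\mapsto(\tau,\,w+\tau u,\,\sigma+(w,u)+Q(u)\tau)
\end{align*}
for $b$ in a lattice $b_0\Z\subset\Q$ and $u$ in a lattice $\Lambda\subset W$. Their automorphy factors are trivial. A holomorphic modular form $f\neq0$ therefore has an expansion
\[
f=\sum_{t\in b_0^{-1}\Z,\ t\geq0}\phi_t(\tau,w)\,e^{2\pi it\sigma},
\]
and for $u,u'\in\Lambda$ we have
\begin{equation}
\label{eq:theta}
\phi_t(\tau,w+\tau u+u')=e^{-2\pi it((w,u)+Q(u)\tau)}\phi_t(\tau,w).
\end{equation}
Let $v_J(f)$ be the least $t$ with $\phi_t\neq0$. Up to a constant factor, it is the order of $f$ along the boundary divisor of a toroidal compactification which dominates $C_J$.

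\begin{proposition}
\label{prop:order}
There are $c,m_0>0$, depending only on $L$, $\Gamma$ and $J$, with the following property. Let $\lambda\in L\cap J^\perp$ be primitive of norm $m\geq m_0$. If a holomorphic modular form $f\neq 0$ of any weight vanishes to order at least $e$ along $Z_\lambda$, then
\[
v_J(f)\geq c\,e\,m^{n/2-1}.
\]
\end{proposition}

\begin{proof}
Let $N$ be as in Lemma \ref{lem:orbit}. We may assume that $\Lambda\subset NL$. Let $K$ and $\bar\lambda$ be the images of $L\cap J^\perp$ and $\lambda$ under the projection $J^\perp=J\oplus W\to W$, and put
\[
\Omega=\{y\in\bar\lambda+NK:\ Q(y)=m\}.
\]
This set contains $\bar\lambda$. Since $n-2\geq5$, we can apply Lemma \ref{lem:rep} to the finitely many cosets of $NK$ in $K$. For large $m$ we obtain
\begin{equation}
\label{eq:omega}
|\Omega|\gg m^{n/2-2}.
\end{equation}

Put $t=v_J(f)$, and choose $\tau,w_0$ with $\phi_t(\tau,w_0)\neq0$. For $0\neq u\in\Lambda$, consider the entire function $g(x)=\phi_t(\tau,w_0+xu)$. By \eqref{eq:theta} and the argument principle, it has exactly $2tQ(u)$ zeros modulo $\Z+\Z\tau$. We now exhibit many of them.

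Let $y\in\Omega$ with $(y,u)\neq0$. Choose $\lambda'\in\lambda+N(L\cap J^\perp)$ projecting to $y$. Then $r=|(y,u)|/N=|(\lambda',u/N)|$ is a positive integer. The vectors
\[
\lambda_{a,b}=\lambda'+N(ae_1+be_2),\qquad 0\leq a,b<r,
\]
have norm $m$ and are congruent to $\lambda$ modulo $NL$. If $\lambda_{a,b}\in pL$ for a prime $p$, then $p\nmid N$, and pairing with $u/N\in L$ shows that $p\mid r$. For such a prime this happens for at most one class of $(a,b)$ modulo $p$, because $e_1,e_2$ are independent in $L/pL$. Hence at least
\[
r^2\prod_{p\mid r}(1-p^{-2})\geq r^2/2
\]
of the vectors $\lambda_{a,b}$ are primitive. By Lemma \ref{lem:orbit} these lie in $\Gamma\lambda$.

For each of them, $f$ is divisible by the $e$-th power of
\[
(\lambda_{a,b},z)=(\lambda',z)+N(a\tau+b).
\]
This function does not depend on $\sigma$, so $\phi_t$ is divisible by its $e$-th power as well. For fixed $\tau$ it is an affine function of $w$ with linear part $(y,w)$. We obtain at least $r^2/2$ zeros of $g$ of order at least $e$, and they are distinct modulo $\Z+\Z\tau$.

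Two elements of $\Omega$ are proportional only if they agree up to sign. Different pairs $\pm y$ therefore give non-parallel hyperplanes in the divisor of $\phi_t(\tau,\cdot)$, and their contributions to the divisor of $g$ add up. Consequently,
\[
2tQ(u)\geq\frac{e}{4N^2}\sum_{y\in\Omega}(y,u)^2 .
\]
We sum this over a fixed basis $u_1,\dots,u_{n-2}$ of $\Lambda$. Since $\sum_j(y,u_j)^2\gg Q(y)=m$, we get $t\gg e\,m\,|\Omega|$. The assertion now follows from \eqref{eq:omega}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:int}}
\label{sect:mainproof}

Let $R$ be the ring of holomorphic modular forms for $\Gamma$ of weight divisible by $k_0$. We choose $k_0$ such that $\calL^{k_0}$ extends to a very ample line bundle on $X^*$ and $R$ is generated in weight $k_0$. Then $R$ is a finitely generated normal domain with $\Proj R=X^*$. We write $\fp_J$ for the homogeneous prime ideal of $C_J$.

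Pull back the total space of $\calL^{-k_0}$ to a toroidal compactification. It maps birationally to $\Spec R$, and its boundary divisor dominating $C_J$ defines a divisorial valuation with center $\fp_J$. On homogeneous elements this valuation is a fixed multiple of $v_J$.

Let $Z$ be a prime special divisor of sufficiently large norm $m$, with homogeneous ideal $\fz$, and suppose that $C_J\subset Z$. By Lemma \ref{lem:boundary} we can write $Z=Z_\lambda$ with $\lambda\in L\cap J^\perp$ primitive. The ideal $\fz^{(e)}$ is generated by modular forms vanishing to order at least $e$ along $Z$. Proposition \ref{prop:order} and Theorem \ref{thm:ca}(i) therefore give
\begin{equation}
\label{eq:symb}
\fz^{(e)}\subset\fp_J^{(t)}\qquad\text{for all positive integers } t\leq c_0\,e\,m^{n/2-1}.
\end{equation}
As there are finitely many boundary curves, $c_0>0$ can be chosen independently of $Z$, $J$ and $e$.

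\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:boundary}, there are finitely many possibilities for the intersection of a prime special divisor with the boundary. We fix one of them,
\[
B=C_{J_1}\cup\dots\cup C_{J_\ell},\qquad \ell\geq1,
\]
and consider the set $\mathcal{S}_B$ of all prime special divisors with this intersection. Put $\fb=\fp_{J_1}\cdots\fp_{J_\ell}$. By Proposition \ref{prop:class}, there are $D_1,\dots,D_s\in\mathcal{S}_B$ whose classes form a basis of the span of all $[Z]$ with $Z\in\mathcal{S}_B$. Let $\fd_i\subset R$ be the ideal of $D_i$.

The divisor $D_i$ is Cartier on $X^*\setminus B$, because $X$ is smooth and $D_i$ meets the boundary only in $B$. Hence $\fd_i$ is invertible outside $V(\fb)$, and there is an $a\geq1$ such that
\begin{equation}
\label{eq:cartier}
\fb^a\subset\fd_i\fd_i^{-1}\qquad(1\leq i\leq s).
\end{equation}
We also fix an $h$ for which Theorem \ref{thm:ca}(ii) holds for all $\fp_{J_j}$.

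Let $Z\in\mathcal{S}_B\setminus\{D_1,\dots,D_s\}$ have norm $m$. Proposition \ref{prop:class} gives rational numbers $r_i=O(m^{n/4+1/2})$ with $[Z]+\sum_i r_i[D_i]=0$. The boundary has codimension at least two. So for a suitable $e\geq1$ the numbers $c_i=er_i$ are integers, and there is a meromorphic modular form $\Psi$ of weight divisible by $k_0$ such that
\begin{equation}
\label{eq:psi}
\dv(\Psi)=eZ+\sum_ic_iD_i
\end{equation}
on $X^*$. As an element of the fraction field of $R$, it has divisor $e\fz+\sum_ic_i\fd_i$. Put
\[
t=1+a\ell\sum_i|c_i|=O(e\,m^{n/4+1/2}).
\]
The hypothesis $n\geq7$ means that $n/2-1>n/4+1/2$. Hence $ht\leq c_0\,e\,m^{n/2-1}$ as soon as $m$ exceeds a bound which is independent of $e$. By \eqref{eq:symb} we then have
\[
\fz^{(e)}\subset\fp_{J_j}^{(ht)}\subset\fp_{J_j}^t\qquad(1\leq j\leq\ell).
\]
Lemma \ref{lem:crit} shows that $Y=\Spec R\setminus V(\fz)$ is affine.

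The projection $\pi:Y\to X^*\setminus Z$ is a $\mathbb{G}_m$-torsor. For any quasi-coherent sheaf $\mathcal{G}$, the group $H^1(X^*\setminus Z,\mathcal{G})$ is therefore a direct summand of $H^1(Y,\pi^*\mathcal{G})=0$. By Serre's criterion, $X^*\setminus Z$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
We first treat the group $\Gamma$ of Section \ref{sect:special}. Weighted special divisors on the canonical model of an orthogonal Shimura variety are defined over the reflex field (see \cite{Ku}), and all the $H(m,S)$ occur at one finite level. So there is a single number field $F$ over which $X^*$, $\calL^{k_0}$, the boundary curves and all $H(m,S)$ are defined. By \eqref{eq:moebius}, all prime special divisors are defined over $F$.

Spread out the resulting $F$-form of $R$ to a graded domain $\calR$ which is finitely generated in weight $k_0$ over $A=\calO_F[1/M]$. For sufficiently divisible $M$, the ring $A$ is principal, $\calR$ is normal, and every prime element of $A$ generates a prime ideal of $\calR$. Put $\mathcal{X}=\Proj\calR$. We replace $\fz$, $\fd_i$ and $\fp_J$ by their contractions to $\calR$ and define $\fb$ as before. There are only finitely many inclusions \eqref{eq:cartier}, so they hold in $\calR$ after enlarging $M$ once more. None of these choices depends on $Z$.

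The form $\Psi$ in \eqref{eq:psi} is determined up to a scalar by its weight and divisor, and can thus be chosen rational over $F$. Every vertical prime divisor of $\Spec\calR$ is defined by a prime element of $A$. After multiplying $\Psi$ by an element of $F^\times$, its divisor on $\Spec\calR$ is therefore $e\fz+\sum_ic_i\fd_i$. The symbolic powers of $\fz$ and $\fp_J$ in $\calR$ are the contractions of those in $R$, so \eqref{eq:symb} remains valid. Finally, Theorem \ref{thm:ca}(ii) and Lemma \ref{lem:crit} apply to the excellent normal domain $\calR$. The preceding proof now shows that the complement of the closure of $Z$ in $\mathcal{X}$ is affine for all large $m$.

For a general congruence subgroup, we enlarge $F$ and $M$ so that the covering in Section \ref{sect:special} extends to a finite surjective morphism of normal projective models. The reduction given there then applies to these models.
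\end{proof}

\subsection{Proof of Corollary \ref{cor:main} and Theorem \ref{thm:k3}}

From now on $\Gamma$ is again an arbitrary congruence subgroup.

\begin{proof}[Proof of Corollary \ref{cor:main}]
Suppose that $Y=X_\Gamma^*\setminus Z$ is affine. Let $\calM_k$ be the coherent sheaf on $X_\Gamma^*$ of modular forms of weight $k$. Since the boundary has codimension at least two, the algebra in (i) is $\bigoplus_{k\in\Z}H^0(Y,\calM_k)$. For suitable $k_0>0$, the sheaf $\calM_{k_0}$ is invertible and $\calM_{k+k_0}=\calM_k\otimes\calM_{k_0}$. The summands with $k_0\mid k$ form the coordinate ring of a $\mathbb{G}_m$-torsor over $Y$, which is an affine variety. The whole algebra is a finite module over this ring. This proves (i).

The variety $X_\Gamma\setminus Z$ arises from the normal affine variety $Y$ by removing a closed subset of codimension at least two. It is affine precisely when this subset is empty, which proves (ii).

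In the situation of (iii), $Y$ is a smooth affine variety of dimension $n$. By the Andreotti--Frankel theorem and Poincar\'e duality, $H^i_c(Y,\mathbb{E})=H_{2n-i}(Y,\mathbb{E})=0$ for $i<n$. The long exact sequence for cohomology with compact support gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:k3}]
Here $L=I\!I_{2,2}\oplus E_8\oplus E_8\oplus\langle2d\rangle$, and $\Gamma$ consists of the isometries which preserve $\calD^+$ and act trivially on the discriminant group $L'/L$. Every boundary point lies on a boundary curve. By Corollary \ref{cor:main}(ii), it therefore suffices to show that a given curve $C_J$ lies on all but finitely many prime special divisors.

As $d$ is squarefree, $L'/L$ has no non-zero isotropic element. Hence $J\cap L'=J\cap L$, and there is a splitting $L=I\!I_{2,2}\oplus K$ with $J\cap L\subset I\!I_{2,2}$. The lattice $K$ lies in the genus of $E_8\oplus E_8\oplus\langle2d\rangle$, so each $K_p$ splits a hyperbolic plane. It follows that for $\nu\in K'$ the coset $\nu+K$ locally represents every $m\in Q(\nu)+\Z$.

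Let $\lambda$ be primitive in $L'$, of norm $m$ and class $\nu\in L'/L=K'/K$. If $m$ is large, Lemma \ref{lem:rep} provides $y\in\nu+K$ with $Q(y)=m$. For a primitive $e_1\in J\cap L$, the vector $y+e_1$ is primitive in $L'$ and has the same norm and class as $\lambda$. By Eichler's criterion \cite[Proposition 3.3]{GHS}, it lies in $\Gamma\lambda$. Since it is orthogonal to $J$, we have $C_J\subset Z_\lambda$.
\end{proof}

\subsection{Small dimensions}
\label{sect:sharp}

In rank at most four, Lemma \ref{lem:rep} can fail at an anisotropic prime. This leads to the following counterexamples.

\begin{proposition}
\label{prop:sharp}
Let $4\leq n\leq6$ and $L=I\!I_{2,2}\oplus K$, where $K=\Z^{n-2}$ carries the form $x_1^2+9(x_2^2+\dots+x_{n-2}^2)$. For every $\Gamma$ there are infinitely many prime special divisors whose complement in $X_\Gamma^*$ is not affine.
\end{proposition}

\begin{proof}
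We use the coordinates of Section \ref{sect:fj} for a standard basis $e_1,e_2,f_1,f_2$ of $I\!I_{2,2}$. Let $v$ be the first basis vector of $K$. For $j\geq1$ the vector $\lambda_j=2^jv+e_1$ is primitive of norm $m=4^j$. Hence the divisors $Z_{\lambda_j}$ are distinct, and they all contain $C_J$. Fix $j$ and put $Z=Z_{\lambda_j}$.

In a representation of $4^j$ as a sum of four squares, each entry is zero or, up to sign, a power of $2$. So $\pm2^jv$ are the only vectors of norm $m$ in $K$. For $\lambda\in\Gamma\lambda_j\cap J^\perp$, it follows that $w_1\in\Q+\Q\tau$ on $\calD_\lambda$.

Now let $\lambda\in\Gamma\lambda_j\setminus J^\perp$ and $z\in\calD_\lambda$. The projection of $e_1-\tau e_2$ to the orthogonal complement of $z,\bar z$ has hermitian square length $\Im(\tau)^2/\Delta(z)$. By the Cauchy--Schwarz inequality,
\[
|(\lambda,e_1)-\tau(\lambda,e_2)|^2\leq 2m\,\Im(\tau)^2/\Delta(z).
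\]
The integers $(\lambda,e_1)$ and $(\lambda,e_2)$ are not both zero. Thus $\Delta(z)$ is bounded in terms of $m$ and $\tau$.

Fix $\tau$ and a value $w_1\notin\Q+\Q\tau$. By the above, for large $C$ the set of points with these two coordinates and with $\Delta(z)>C$ does not meet the preimage of $Z$. On this set, a regular function $f$ on $X_\Gamma^*\setminus Z$ has an expansion $\sum_t\phi_t\,e^{2\pi it\sigma}$ with $t\in b_0^{-1}\Z$. Its coefficients are entire in $w_2,\dots,w_{n-2}$ and satisfy \eqref{eq:theta} for $u,u'\in\Lambda\cap v^\perp$. This lattice is non-zero because $n\geq4$. If $\phi_t\neq0$, its restriction to a suitable line has $2tQ(u)$ zeros modulo periods, and so $t\geq0$.

Hence $f$ stays bounded as $\Im(\sigma)\to\infty$ with $\tau$ and $w$ fixed. These points converge in $X_\Gamma^*$ to a point of $C_J\subset Z$. If $X_\Gamma^*\setminus Z$ were a closed subvariety of an affine space, some coordinate function would be unbounded along them. Therefore it is not affine.
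\end{proof}

\begin{thebibliography}{HLMY}

\bibitem[Bo1]{Bo1} \emph{R. E. Borcherds}, The moduli space of Enriques surfaces and the fake monster Lie superalgebra, Topology \textbf{35} (1996), 699--710.

\bibitem[Bo2]{Bo2} \emph{R. E. Borcherds}, The Gross--Kohnen--Zagier theorem in higher dimensions, Duke Math. J. \textbf{97} (1999), 219--233. Correction: \textbf{105} (2000), 183--184.

\bibitem[BKPS]{BKPS} \emph{R. E. Borcherds, L. Katzarkov, T. Pantev, and N. I. Shepherd-Barron}, Families of K3 surfaces, J. Algebraic Geom. \textbf{7} (1998), 183--193.

\bibitem[Br]{Br} \emph{J. H. Bruinier}, Borcherds products with prescribed divisor, Bull. Lond. Math. Soc. \textbf{49} (2017), 979--987.

\bibitem[BBK]{BBK} \emph{J. H. Bruinier, J. I. Burgos Gil, and U. K\"uhn}, Borcherds products and arithmetic intersection theory on Hilbert modular surfaces, Duke Math. J. \textbf{139} (2007), 1--88.

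\bibitem[BF]{BF} \emph{J. H. Bruinier and E. Freitag}, Local Borcherds products, Ann. Inst. Fourier \textbf{51} (2001), 1--26.

\bibitem[BM]{BM} \emph{J. H. Bruinier and M. M\"oller}, Cones of Heegner divisors, J. Algebraic Geom. \textbf{28} (2019), 497--517.

\bibitem[BZ]{BZ} \emph{J. H. Bruinier and S. Zemel}, Special cycles on toroidal compactifications of orthogonal Shimura varieties, Math. Ann. \textbf{384} (2022), arXiv:1912.11825.

\bibitem[GHS]{GHS} \emph{V. Gritsenko, K. Hulek, and G. K. Sankaran}, Abelianisation of orthogonal groups and the fundamental group of modular varieties, J. Algebra \textbf{322} (2009), 463--478.

\bibitem[Ha]{Ha} \emph{R. Hartshorne}, Algebraic geometry, Graduate Texts in Mathematics \textbf{52}, Springer-Verlag (1977).

\bibitem[HLMY]{HLMY} \emph{C. Huang, Z. Li, M. K.-H. M\"uller, and Z. Ye}, The Picard group of the Baily--Borel compactification of the moduli space of quasi-polarized K3 surfaces and generalizations, preprint (2024), arXiv:2411.12931.

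\bibitem[HS]{HS} \emph{R. H\"ubl and I. Swanson}, Discrete valuations centered on local domains, J. Pure Appl. Algebra \textbf{161} (2001), 145--166.

\bibitem[Ku]{Ku} \emph{S. Kudla}, Algebraic cycles on Shimura varieties of orthogonal type, Duke Math. J. \textbf{86} (1997), 39--78.

\bibitem[Lo]{Lo} \emph{E. Looijenga}, Compactifications defined by arrangements, II: Locally symmetric varieties of type IV, Duke Math. J. \textbf{119} (2003), 527--588.

\bibitem[Ma]{Ma} \emph{D. Maulik}, Supersingular K3 surfaces for large primes, Duke Math. J. \textbf{163} (2014), 2357--2425.

\bibitem[McG]{McG} \emph{W. J. McGraw}, The rationality of vector valued modular forms associated with the Weil representation, Math. Ann. \textbf{326} (2003), 105--122.

\bibitem[Re]{Re} \emph{D. Rees}, Izumi's theorem, in: Commutative algebra (Berkeley, 1987), MSRI Publ. \textbf{15}, Springer-Verlag (1989), 407--416.

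\bibitem[Sch]{Sch} \emph{P. Schenzel}, Symbolic powers of prime ideals and their topology, Proc. Amer. Math. Soc. \textbf{93} (1985), 15--20.

\bibitem[Sh]{Sh} \emph{G. Shimura}, Inhomogeneous quadratic forms and triangular numbers, Amer. J. Math. \textbf{126} (2004), 191--214.

\bibitem[Sw]{Sw} \emph{I. Swanson}, Linear equivalence of ideal topologies, Math. Z. \textbf{234} (2000), 755--775.

\end{thebibliography}
\end{document}
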